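# Greedy Hot-Potato Routing on the Hypercube in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we study greedy hot-potato routing on the $N$-node hypercube, a scheme proposed by Borodin and Hopcroft in 1982. We consider a memoryless algorithm in which each node advances as many packets as it can. Ties are broken at random, with probability proportional to the product of the remaining distances of the deflected packets. We prove that this algorithm delivers every permutation in $(\log N)^{O(1)}$ steps with high probability. To our knowledge, no bound of the form $N^{o(1)}$ was previously known for any greedy algorithm. We also show that deflections are indispensable: some permutations need $N^{\Omega(1)}$ steps under every schedule that uses only shortest paths.

**Keywords:** Hot-potato routing; deflection routing; hypercube; greedy algorithms; entropy method

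## 1 Introduction

Hot-potato routing is a way of running a synchronous network without buffers [1]. A packet that reaches a node other than its destination must leave at the next step. When several packets compete for the same links, some are *deflected*, that is, sent away from their destinations.

The simplest algorithms of this kind are *greedy*: a packet is deflected only if every link that would bring it closer to its destination is used by another advancing packet [2]. Borodin and Hopcroft [4] proposed greedy deflection routing for permutations of the $d$-dimensional hypercube, which has $N=2^d$ nodes. They reported promising experiments and left the analysis open. The worst-case bounds obtained since then are exponential in $d$, and it has remained open whether any greedy algorithm runs in time polynomial in $d$.

Greediness rules out the standard remedy for congestion, which sends each packet to a random intermediate node [20]. A greedy packet cannot choose to make a detour. It has to enter a congested region, and one must show that the resulting jam dissolves by itself.

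In this paper we answer the question affirmatively (Theorem 6.1). Our algorithm advances the maximum possible number of packets at every node and every step. It uses no clock, no memory at the nodes, and no header apart from the destination. The exponent in the bound is large, and we have not tried to optimise it.

Our idea is to view the algorithm as a zero-temperature dynamics. A jam can last only if its energy stops falling and its entropy stops rising, so that its law is close to an equilibrium. We exclude this in three steps:

- Near equilibrium, two packets whose routes meet can exchange places without much loss of probability.
- After a suitable conditioning, packets are almost pairwise independent. The exchanges then force the law of a single packet to factorise where its route first meets heavy traffic.
- Such a factorisation is impossible when the destinations are distinct.

Section 2 reviews earlier work, and Section 3 defines the algorithm. Section 4 treats exchanges, and Section 5 rules out approximate equilibria. In Section 6 we bound the routing time and compare it with that of shortest-path routing. Section 7 lists what remains open. The longer proofs are collected in Appendix A.

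## 2 Related work

Prager [18] analysed the Borodin–Hopcroft scheme for a special class of permutations, and Greenberg and Hajek [11] gave an approximate analysis for random traffic. The closest worst-case result is due to Hajek [13]. He showed that giving priority to the packets nearest their destinations delivers $k$ packets in $d+2(k-1)$ steps, which is linear in $N$ for a permutation. Borodin, Rabani and Schieber [5] proved bounds of a similar form in other settings.

Fast hot-potato algorithms for the hypercube are known when greediness is dropped. Feige and Raghavan [10] analysed one for random destinations, and Newman and Schuster [17] gave one based on sorting. For greedy routing on meshes, Ben-Dor, Halevi and Schuster [2] obtained bounds that grow exponentially with the dimension. Busch, Herlihy and Wattenhofer [6] gave a nearly optimal randomized algorithm in dimension two.

Maximum-advance algorithms were studied by Feige [8] and by Feige and Krauthgamer [9], with an emphasis on livelock. The monotonicity of our energy rests on an observation from that line of work: a deflected packet can always advance by going straight back.

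We use four standard techniques, and prove the versions we need. They are the entropy method for particle systems [12], the counting of paths between configurations [14], decorrelation by random conditioning [16, 19], and Shearer's inequality [7].

## 3 Preliminaries

This section defines the algorithm and rewrites it as a dynamics on the edges of the cube. Throughout, $d$ is sufficiently large, logarithms are natural, and constants in $O(\cdot)$ are absolute.

### 3.1 Model and algorithm

The nodes are the vectors of $\mathbb F_2^d$. Node $v$ is joined to $v+\mathbf e_j$ by an edge of *direction* $j$. In each step, an edge carries at most one packet each way. A packet is removed when it reaches its destination, and every other packet must move. A packet *advances* if its distance from its destination decreases, and is *deflected* otherwise.

An *instance* is a set of packets with pairwise distinct destinations, with at most $d$ packets at each node. Permutations are a special case. We name each packet by its destination.

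**Definition 3.1 (The algorithm).** At each step, each node $v$ considers the assignments of its packets to distinct outgoing links that advance the largest possible number of packets. It chooses one of them, using fresh randomness, with probability proportional to
$$\prod_{y\text{ deflected}}\operatorname{dist}(v,y).$$

**Example.** Let node $0$ hold the packets $\mathbf e_1$, $\mathbf e_1+\mathbf e_2$, $\mathbf e_2+\mathbf e_3$ and $\mathbf e_1+\mathbf e_3$. Exactly three can advance. If $\mathbf e_1$ is deflected, the others can advance in two ways, each of weight 1. If another packet is deflected, there is one way, of weight 2. Hence each packet is deflected with probability $1/4$.

### 3.2 Configurations

Packets that start at nodes of opposite parity never meet, so we treat the two classes separately. In any step, an edge carries at most one packet of a given class. We may therefore picture packets as sitting on edges, with the even and the odd nodes taking turns to rearrange their incident edges.

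Fix a set $Y$ of $M\ge1$ destinations. The *head* of a packet $y$ on an edge is the endpoint nearer to $y$.

**Definition 3.2.** A *configuration* $\sigma$ places the packets of some subset of $Y$ on distinct edges. It also gives each of these packets $y$ a *word*, which is an ordering of the coordinates in which its head differs from $y$. The *route* of $y$ is the shortest path from its head to $y$ that flips the coordinates in this order. The *energy* $\Psi(\sigma)$ is the sum of $1+|w|$ over the words $w$ of the packets present.

Words have length less than $d$, so a route has at most $d$ nodes. We write $\bar w=\sum_i\mathbf e_{w_i}$, so that a packet $y$ with word $w$ has head $y+\bar w$. Words are used only in the analysis. A law on configurations is *symmetric* if, given the placement, the words are independent and uniformly ordered.

Two configurations are in the same *$v$-class* if they agree on all edges not incident to $v$ and contain the same packets, except possibly for packet $v$. Node $v$ is *settled* in $\sigma$ if $\sigma$ has minimum energy in its $v$-class. Let $T_v$ be the Markov operator that replaces $\sigma$ by a uniformly chosen configuration of minimum energy in its $v$-class.

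**Proposition 3.1.** *Each $T_v$ is idempotent and preserves symmetry, and the operators of non-adjacent nodes commute. The effect of $T_v$ on placements is the action of node $v$ in Definition 3.1.*

Thus every step after the first applies $T_v$ to all nodes of one parity, and the parity alternates.

### 3.3 Distance from equilibrium

We write $H$ for entropy, $I$ for mutual information and $\mathrm{KL}$ for relative entropy. The squared Hellinger distance $h^2(p,q)=\sum(\sqrt p-\sqrt q)^2$ is at most $\mathrm{KL}(p\|q)$, and also at most $\sum|p-q|$. For a law $\nu$ on configurations, put
$$D_v(\nu)=h^2(\nu,T_v\nu),\qquad D(\nu)=\sum_v D_v(\nu).$$
The sum runs over the nodes of both parities.

## 4 Exchanging Packets

Here we show that a law $\nu$ with small $D(\nu)$ is nearly invariant under certain exchanges of distant packets. We first consider moves at one node and then compose them.

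### 4.1 Elementary moves

**Lemma 4.1.** *Let $v$ be settled in $\sigma$. Each of the following moves yields a configuration with the same $v$-class and the same energy.*

1. *(Push.) Let $y$ have head $v$ and a word beginning with $j$. Then the edge at $v$ of direction $j$ holds another packet $q$. Interchange the edges of $y$ and $q$, and move the letter $j$ from the front of the word of $y$ to the front of the word of $q$.*
2. *(Trade.) Let two packets have head $v$. Interchange their edges and keep their words.*

In a push we say that $q$ is *displaced*. Pushing $q$ undoes the move.

**Example.** Suppose the four packets above sit on the edges at $0$ of directions $4,1,2,3$, respectively. Then node $0$ is settled. Pushing $\mathbf e_1$ displaces $\mathbf e_1+\mathbf e_2$ and leaves the energy unchanged. Packet $\mathbf e_1$ now has an empty word, so node $\mathbf e_1$ is unsettled, and its next update lowers the energy.

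Call $v$ *bad* in $\sigma$ if it is unsettled, or if some push or trade at $v$ leads to a configuration $\sigma'$ with $\nu(\sigma')<(1-\frac1{8d})\nu(\sigma)$.

**Lemma 4.2.** *Under $\nu$, the expected number of bad nodes is $O(d^4)D(\nu)$.*

### 4.2 Exchanges at a distance

**Definition 4.1.** A *meeting* in $\sigma$ is a triple $(y,y',t)$, with $y\ne y'$, such that the routes of $y$ and $y'$ are at the same node after exactly $t$ steps. Write their words as $\alpha\gamma$ and $\alpha'\gamma'$, with $|\alpha|=|\alpha'|=t$. The *exchange* interchanges the edges of $y$ and $y'$ and gives them the words $\alpha'\gamma$ and $\alpha\gamma'$, respectively. The meeting *fails* if the result is not a configuration, or has $\nu$-probability less than $\nu(\sigma)/2$.

We will realise exchanges by sequences of elementary moves. We need to set aside the nodes through which too many such sequences pass.

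If an edge $f$ holds a packet with a nonempty word, let $\operatorname{next}(f)$ be the first edge of that packet's route. Let $A_\sigma(f)$ be the set of occupied edges $f'$ such that $\operatorname{next}^r(f')=f$ for some $0\le r<d$.

Put $B=d^{13}$. A node is *crowded* if it lies on more than $B$ routes, or is incident to an edge $f$ with $|A_\sigma(f)|>B$. Each route has at most $d$ nodes, and each occupied edge belongs to at most $d$ sets $A_\sigma(f)$. Hence
$$\text{at most } 3dM/B \text{ nodes are crowded.}\tag{1}$$

Let $X_1(\sigma)$ count the packets whose routes contain no crowded node. Let $X_2(\sigma)$ count the failing meetings $(y,y',t)$ for which the first $t+1$ nodes of both routes are uncrowded.

**Lemma 4.3.** *For every law $\nu$,*
$$\mathbb E_\nu X_1\le O(d^{20})D(\nu),\qquad \mathbb E_\nu X_2\le O(d^{49})D(\nu)+d^2M.$$

## 5 Absence of Equilibria

We now show that $D(\nu)$ cannot be small while many packets remain. Suppose, for a contradiction, that
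$$\nu\text{ is symmetric},\qquad \mathbb E_\nu[\text{number of packets}]\ge M/2,\qquad D(\nu)\le d^{-43}M.\tag{2}$$

### 5.1 Decoupling

The *state* $s_y$ of packet $y$ records its edge and word, or its absence. It takes at most $d^{d+1}$ values, so $H(s_y)\le d^2$.

**Lemma 5.1.** *Assume (2). One can condition $\nu$ on the states of some set $\Pi\subseteq Y$ of packets so that the conditional law $\mathbb P$ has the following properties. Packets outside $\Pi$ are called free.*

1. *The expected number of free packets present is at least $M/8$.*
2. *The sum of $I(s_y;s_{y'})$ over ordered pairs of distinct free packets is at most $64d^2M$.*
3. *$\mathbb EX_1=O(d^{-2}M)$ and $\mathbb EX_2=O(d^6M)$, where $X_2$ is still defined using $\nu$.*

### 5.2 The law of a single packet

For a free packet $y$, let $x(y,w)$ be the $\mathbb P$-probability that $y$ is present and has word $w$. Set $x=0$ in all other cases. These weights are supported on words of length less than $d$ and are invariant under permuting the letters of $w$. For all nodes $y$ and $z$, they satisfy
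$$\sum_w x(y,w)\le1,\qquad \sum_w x(z+\bar w,w)\le d,\qquad \frac M8\le\sum_{y,w}x(y,w)\le M.\tag{3}$$
The first inequality uses the distinctness of the destinations. The second holds because at most $d$ packets have head $z$.

Define the marginal weights of a prefix and of a suffix by
$$c(z,\alpha)=\sum_\gamma x(z+\bar\alpha+\bar\gamma,\alpha\gamma),\qquad r(y,t,\gamma)=\sum_{|\alpha|=t}x(y,\alpha\gamma).$$

**Definition 5.1.** A pair $(y,w)$ *splits* if $w=\alpha\gamma$ for some nonempty $\alpha$ with
$$x(y,w)\le 4d^{-8}\,c(y+\bar w,\alpha)\,r(y,|\alpha|,\gamma).$$

**Lemma 5.2.** *Under (2), the pairs that do not split have total weight $O(d^{-3/2}M)$.*

The next lemma is a counting statement and makes no reference to the dynamics.

**Lemma 5.3.** *Let $x$ be any nonnegative weights that are supported on words of length less than $d$, are invariant under permuting letters, and satisfy (3). Then the pairs that do not split have total weight at least $M/(10d)$.*

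For large $d$ these two conclusions are incompatible. So (2) is impossible, which proves the following.

**Theorem 5.1.** *If $\nu$ is symmetric and its expected number of packets is at least $M/2$, then $D(\nu)>d^{-43}M$.* ∎

## 6 Routing Time

### 6.1 The upper bound

To turn Theorem 5.1 into a time bound, we use the free energy
$$F(\mu)=d^3\,\mathbb E_\mu\Psi-H(\mu),$$
which lies between $-d^2M$ and $d^4M$.

**Lemma 6.1.** *Let $\mu$ be symmetric and invariant under the operators of all nodes of one parity. Let $\mu'$ be the law after all nodes of the other parity are updated. If the expected number of packets under $\mu'$ is at least $M/2$, then*
$$F(\mu)-F(\mu')\ge d^{-88}M/32.$$

We can now prove the main result.

**Theorem 6.1.** *Let $d$ be sufficiently large. For every instance and every integer $r\ge0$, the algorithm of Definition 3.1 delivers all packets within $1+(d+r)d^{93}$ steps with probability at least $1-2^{-r}$. In particular, it routes every permutation in $(\log N)^{O(1)}$ steps with probability at least $1-1/N$.*

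*Proof.* Consider one parity class, and condition on its placement during some step. Let $Y$ be the set of its $M$ remaining packets, and give them uniformly ordered words.

After one update, the law is symmetric and invariant under the operators just applied. From then on, Lemma 6.1 applies to every update that leaves at least $M/2$ packets in expectation. Since $F$ ranges over an interval of length at most $2d^4M$, there are at most $64d^{92}$ such updates.

The expected number of packets in each class therefore at least halves every $d^{93}$ steps. There are at most $2^d$ packets initially, so after $d+r$ such periods the expected number is at most $2^{-r}$. Markov's inequality completes the proof. ∎

**Remark 6.1.** The nodes can make their choices in time polynomial in $d$. After adding dummy packets, the maximum-advance assignments correspond to the perfect matchings in the graph of tight edges of an assignment problem. The method of [15] samples weighted perfect matchings within total variation distance $8^{-d}$ in polynomial time. Over polynomially many steps, this adds $o(1/N)$ to the failure probability.

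### 6.2 Comparison with shortest-path routing

One might regard a deflection as a substitute for waiting in a buffer. The next result shows that deflections achieve much more, so Theorem 6.1 cannot be proved by emulating a buffered shortest-path algorithm.

**Theorem 6.2.** *There is a permutation of the $d$-cube such that, for every choice of shortest paths for its packets, some node is an interior point of $2^{\Omega(d)}$ paths. Consequently, every schedule that uses only shortest paths takes $N^{\Omega(1)}$ steps, even with unbounded buffers and full knowledge of the permutation.*

## 7 Conclusions

We have shown that a memoryless maximum-advance algorithm routes every permutation of the hypercube in polylogarithmic time. This settles whether greedy hot-potato routing can be fast on the hypercube in the worst case. We have also shown that no algorithm confined to shortest paths can do the same.

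Two sharper questions remain open. The first is whether a greedy algorithm can achieve the optimal time $O(\log N)$. The second is whether the result holds for other tie-breaking rules, in particular for uniform or deterministic ones. Our proof depends on the weights in Definition 3.1: they arise from counting words, and they make a push preserve probability in equilibrium.

## Appendix A Proofs

### A.1 Preliminaries

**Proof of Proposition 3.1.** Deleting a packet lowers the energy, so no minimiser in a $v$-class has packet $v$ on an edge at $v$.

Consider any other packet $y$ on an edge at $v$, and put $\kappa_y=\operatorname{dist}(v,y)$. Its word has length $\kappa_y-1$ if the edge leads from $v$ towards $y$, and length $\kappa_y$ otherwise. So the minimising placements are exactly the maximum-advance assignments. Each of them admits
$$\prod_y(\kappa_y-1)!\ \prod_{y\text{ deflected}}\kappa_y$$
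choices of words, which gives the probabilities in Definition 3.1.

The operator $T_v$ reads and changes only the edges at $v$, so operators of non-adjacent nodes commute. It is idempotent because it preserves $v$-classes. Finally, the law of the new placement depends only on the old placement, the words at $v$ are drawn afresh, and all other words are untouched. Hence symmetry is preserved. ∎

### A.2 Exchanging packets

**Proof of Lemma 4.1.** In a push, moving $y$ to the edge of direction $j$ lowers its energy by 1. Since $v$ is settled, that edge must be occupied by a packet $q$, and moving $q$ to the old edge of $y$ must raise the energy of $q$ by 1. So the head of $q$ changes from $v+\mathbf e_j$ to $v$, and the new words are valid.

In a trade, neither packet can gain energy, since both have head $v$. As $v$ is settled, neither loses energy, so both still have head $v$. ∎

**Proof of Lemma 4.2.** Fix $v$ and put $g(\sigma)=(\sqrt{\nu(\sigma)}-\sqrt{T_v\nu(\sigma)})^2$, so that $\sum_\sigma g(\sigma)=D_v(\nu)$.

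If $v$ is unsettled in $\sigma$, then $T_v\nu(\sigma)=0$, so $\nu(\sigma)=g(\sigma)$.

If $v$ is settled but bad, let $\sigma'$ be the result of an offending move. Then $T_v\nu(\sigma)=T_v\nu(\sigma')$, and therefore
$$\frac{\nu(\sigma)}{(16d)^2}\le\left(\sqrt{\nu(\sigma)}-\sqrt{\nu(\sigma')}\right)^2\le 2g(\sigma)+2g(\sigma').$$
Moves are reversible, and a configuration admits at most $d^2$ moves at $v$. Summing over $\sigma$ gives $\nu(v\text{ is bad})=O(d^4)D_v(\nu)$. Now sum over $v$. ∎

**Proof of Lemma 4.3.** A *descent* of $y$ is a sequence of consecutive pushes of $y$. Suppose a descent takes $y$ through the edges $f_0,f_1,\dots,f_r$. Afterwards, the displaced packets make $\operatorname{next}(f_{i-1})=f_i$ for each $i$. So the descent can be undone from the knowledge of $r$ and $f_0$, and $f_0\in A(f_r)$ in the final configuration.

*Realising an exchange.* Fix $\sigma$ with $\nu(\sigma)>0$ and a meeting $(y,y',t)$ counted by $X_2$. We discard the meeting if the edge of $y'$ lies on the route of $y$. At most $d^2M$ meetings are discarded.

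Delete the longest common suffix from $\alpha$ and $\alpha'$, leaving prefixes of length $s\le t$. The two routes are at a common node $u$ after $s$ steps, and the meeting $(y,y',s)$ has the same exchange. If $s>0$, the routes enter $u$ by different edges.

We plan the following moves. First push $y$ exactly $s$ times, and then push $y'$ exactly $s$ times, obtaining $\sigma=\sigma_0,\sigma_1,\dots,\sigma_{2s}$. Neither packet displaces the other. Indeed, $y'$ starts off the route of $y$, and $y$ ends on an edge at $u$ that $y'$ does not use in its first $s$ steps.

Let $\tau_i$ be obtained from $\sigma_i$ by letting $y$ and $y'$ interchange their edges and the unused parts of their prefixes. Then $\tau_0$ is the result of the exchange, and a trade at $u$ takes $\sigma_{2s}$ to $\tau_{2s}$.

If $q$ is the packet displaced between $\sigma_i$ and $\sigma_{i+1}$, then pushing $q$ takes $\sigma_{i+1}$ back to $\sigma_i$. It likewise takes $\tau_{i+1}$ to $\tau_i$. Our plan is the sequence
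$$\sigma_0,\ \dots,\ \sigma_{2s},\ \tau_{2s},\ \dots,\ \tau_0 .$$

Follow the plan, halting just before the first move whose node is bad in the current configuration. By Lemma 4.1, all moves actually made are legal. There are fewer than $4d$ of them, so every configuration reached has probability at least
$$\left(1-\tfrac1{8d}\right)^{4d}\nu(\sigma)\ge\nu(\sigma)/2.$$
Since the meeting fails, we must halt. We do so in a configuration $\sigma'$ with $\nu(\sigma')\ge\nu(\sigma)/2$, at a node $v$ that is bad in $\sigma'$.

*Counting preimages.* Let $E_0$ consist of the initial edges of $y$ and $y'$ and the first $s$ edges of their routes. Only the contents of these edges change. There are at most $2d$ of them, and each is incident to a node that is uncrowded in $\sigma$.

It follows that at most $B+2d$ routes pass through $u$ in $\sigma'$. Also, an orbit of $\operatorname{next}$ is the same in $\sigma$ and in $\sigma_i$ until it first reaches $E_0$. So for every $\sigma_i$ reached and every $f\in E_0$,
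$$|A_{\sigma_i}(f)|\le\sum_{f'\in E_0}|A_\sigma(f')|\le 2dB.\tag{4}$$

Given $(\sigma',v)$, we recover $(\sigma,y,y',t)$ by the following choices.

1. Choose $t$, $s$ and the position of $\sigma'$ in the plan. There are $O(d^3)$ options.
2. One of $y,y'$ is due to take part in the move at $v$. Choose its edge, in at most $d$ ways. Its route reaches $u$ after a known number of steps, so $u$ is determined.
3. Choose the other packet among those whose routes contain $u$, in at most $B+2d$ ways. If $\sigma'=\tau_i$, we can now reconstruct $\sigma_i$.
4. Choose the initial edge of $y'$ and undo its descent. Then do the same for $y$. By (4), there are at most $(2dB)^2$ options.

At each stage the list of options depends only on $(\sigma',v)$ and the earlier choices. The stated bound holds whenever those choices extend to at least one preimage. Hence there are $O(d^6B^3)=O(d^{45})$ preimages. Together with $\nu(\sigma)\le2\nu(\sigma')$ and Lemma 4.2, this proves the bound on $\mathbb E_\nu X_2$.

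*Packets counted by $X_1$.* Push such a packet along its route, halting as soon as its head is bad. We do halt, because the head of a packet with an empty word is unsettled. As before, $\nu(\sigma')\ge\nu(\sigma)/2$.

A preimage is determined by the number of pushes, the current edge and the initial edge. The argument for (4) bounds the number of options by $O(d^3B)=O(d^{16})$. Lemma 4.2 gives the bound on $\mathbb E_\nu X_1$. ∎

### A.3 Absence of equilibria

**Proof of Lemma 5.1.** Put each packet in $\Pi$ independently with probability $\delta$. Differentiating in $\delta$ gives
$$-\frac{\mathrm d}{\mathrm d\delta}\sum_y\mathbb E_\Pi H(s_y\mid s_{\Pi\setminus\{y\}})=\sum_{y\ne y'}\mathbb E_\Pi I(s_y;s_{y'}\mid s_{\Pi\setminus\{y,y'\}}).$$
The sum of entropies lies in $[0,d^2M]$. So the right-hand side is at most $2d^2M$ for some $\delta\le1/2$.

Sample $\Pi$ with this $\delta$, sample $s_\Pi$ from $\nu$, and condition on the outcome. The conditional expectation in item 1 is at most $M$ and has mean at least $M/4$. It is therefore at least $M/8$ with probability at least $1/7$.

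The sum in item 2 has mean at most $2d^2M$. By Lemma 4.3 and (2), the two conditional expectations in item 3 have means $O(d^{-23}M)$ and $O(d^6M)$. Each of these three quantities exceeds 32 times its mean with probability at most $1/32$. Since $3/32<1/7$, some outcome has all the required properties. ∎

**Proof of Lemma 5.2.** We work under $\mathbb P$ and consider only free packets. Put $n=d^8$.

*Heavy sites.* A *site* is a pair $S=(u,t)$, where $u$ is a node and $0\le t<d$. We make the following definitions by induction on $t$.

- A pair $(y,w)$ *arrives* at $(u,t)$ if its route is at $u$ after $t$ steps and it has arrived at no heavy site $(u',t')$ with $t'<t$.
- The *load* $\ell_S$ is the total weight of the pairs that arrive at $S$.
- The site $S$ is *heavy* if $\ell_S\ge n$.

These notions are deterministic. By (3), sites with $t=0$ have load at most $d$ and are not heavy. Every other site is fed by at most $d$ non-heavy sites. Therefore
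$$\ell_S\le dn,\qquad \sum_S\ell_S\le dM.$$
Let $Z_S$ be the random number of packets that arrive at $S$, so that $\mathbb EZ_S=\ell_S$.

*Approximate independence.* For $i=(y,w)$ and $i'=(y',w')$ with $y\ne y'$, let $G(i,i')$ be the probability that $y$ has word $w$ and $y'$ has word $w'$. Put $G(i,i')=0$ if $y=y'$. Summing over pairs that arrive at $S$, define
$$\Delta_S=\sum_{i,i'}|G(i,i')-x(i)x(i')|,\qquad h_S=\sum_{i,i':\,y\ne y'}\left(\sqrt{G(i,i')}-\sqrt{x(i)x(i')}\right)^2.$$
Two given pairs arrive together at no more than $d$ sites. So $h^2\le\mathrm{KL}$ and Lemma 5.1 give $\sum_Sh_S\le64d^3M$.

By (3), the terms with $y=y'$ contribute at most $\ell_S$ to $\Delta_S$. For the other terms we use
$$|a-b|\le(\sqrt a-\sqrt b)^2+2\sqrt b\,|\sqrt a-\sqrt b|$$
and the Cauchy–Schwarz inequality. This gives $\Delta_S\le\ell_S+h_S+2\ell_S\sqrt{h_S}$.

Also $\operatorname{Var}Z_S=\mathbb E[Z_S(Z_S-1)]-\ell_S^2+\ell_S\le\Delta_S+\ell_S$. Since $\sum_S\ell_S^2\le d^2nM$, a second application of Cauchy–Schwarz yields
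$$\frac1n\sum_S\left(\Delta_S+\operatorname{Var}Z_S\right)=O(d^{-3/2}M).\tag{5}$$

*Few packets meet crowded nodes.* Call a packet *blocked* if it arrives at a site whose node is crowded. By (1), there are at most $3d^2M/B$ such sites. Moreover, $Z_S>2dn$ implies $Z_S\le2(Z_S-\ell_S)^2/(dn)$. So the expected number of blocked packets is at most
$$2dn\cdot\frac{3d^2M}{B}+\frac2{dn}\sum_S\operatorname{Var}Z_S=O(d^{-2}M).\tag{6}$$
A packet that arrives at no heavy site is either blocked or counted by $X_1$. The pairs that arrive at no heavy site thus have total weight $O(d^{-2}M)$.

*Factorisation at a heavy site.* Fix a heavy site $S=(u,t)$ and write $\ell=\ell_S$. A pair whose route is at $u$ after $t$ steps has the form $(u+\bar\gamma,\alpha\gamma)$ with $|\alpha|=t$. Whether it arrives at $S$ depends only on $\alpha$.

We may therefore index the arriving pairs by a product set of pairs $(\alpha,\gamma)$, in which invalid combinations have weight zero. Let $c_S(\alpha)$ and $r_S(\gamma)$ be the marginals of $x$ on this product set, and put
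$$\mathcal E_S=\{(\alpha,\gamma):x(\alpha,\gamma)>4c_S(\alpha)r_S(\gamma)/\ell\}.$$
We have $t\ge1$, $\ell\ge n$, $c_S(\alpha)=c(u+\bar\alpha,\alpha)$ and $r_S(\gamma)\le r(u+\bar\gamma,t,\gamma)$. So every arriving pair outside $\mathcal E_S$ splits.

Let $Z'_S$ count the blocked packets that arrive at $S$. Let $X_{2,S}$ count the meetings in $X_2$ that take place at $u$ after $t$ steps. Among the ordered pairs of packets that arrive at $S$, at most $2Z'_SZ_S+X_{2,S}$ form a failing meeting there.

For fixed $(y,y',t)$, the exchange is injective. It also leaves the packets of $\Pi$ unchanged. So the exchange of a meeting that does not fail reduces $\mathbb P$-probability by a factor of at most 2.

Summing over $(\alpha,\gamma)\in\mathcal E_S$ and all arriving $(\alpha',\gamma')$, we obtain
$$\sum G\big((\alpha,\gamma),(\alpha',\gamma')\big)\le 2\sum G\big((\alpha',\gamma),(\alpha,\gamma')\big)+\mathbb E[2Z'_SZ_S+X_{2,S}].$$
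The sum on the left is at least $\ell\,x(\mathcal E_S)-\Delta_S$. The sum on the right is at most
$$\Delta_S+\sum_{\mathcal E_S}c_S(\alpha)r_S(\gamma)\le\Delta_S+\ell\,x(\mathcal E_S)/4.$$
Finally, $Z'_SZ_S\le2\ell Z'_S+4(Z_S-\ell)^2$, as one sees by separating the cases $Z_S\le2\ell$ and $Z_S>2\ell$. Rearranging gives
$$x(\mathcal E_S)\le 8\,\mathbb EZ'_S+\frac{6\Delta_S+16\operatorname{Var}Z_S+2\,\mathbb EX_{2,S}}{n}.$$

A packet arrives at no more than one heavy site. Summing over the heavy sites and using (5), (6) and Lemma 5.1 gives $\sum_Sx(\mathcal E_S)=O(d^{-3/2}M)$. ∎

**Proof of Lemma 5.3.** Suppose that the pairs that do not split have weight less than $M/(10d)$. These include all pairs with an empty word. By permutation invariance, the pairs $(y,w)$ for which some cyclic rotation of $w$ does not split have weight less than $M/10$.

Fix a length $k$ with $1\le k<d$. For words of this length, write $z=y+\bar w$ and
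$$a(y)=\sum_{|w|=k}x(y,w)\le1,\qquad b(z)=\sum_{|w|=k}x(z+\bar w,w)\le d.$$
Normalise the weights of length $k$ to a probability law. Under this law, let $p_i$ be the conditional probability of $w_i$ given $y,w_1,\dots,w_{i-1}$. Let $q_i$ be its conditional probability given $z,w_1,\dots,w_{i-1}$. Undefined conditional probabilities are set to zero. Then
$$x(y,w)=a(y)\prod_{i=1}^kp_i=b(z)\prod_{i=1}^kq_i.\tag{7}$$

Let $J$ be a cyclic interval of positions, given by its start and its length in $\{1,\dots,k\}$. Let $w_J$ be the word read along $J$. Let $r_J$ be the sum of $x(y,w')$ over the words $w'$ of length $k$ that agree with $w$ outside $J$. For pairs of positive weight, define
$$U_J=\frac{r_J\prod_{i\in J}p_i}{x(y,w)},\qquad V_J=\frac{c(z,w_J)}{b(z)\prod_{i\in J}q_i}.$$

Fix $y$ and the letters outside $J$. Summing $\prod_{i\in J}p_i$ over the letters in $J$, from the largest index to the smallest, gives at most 1. Hence $\sum xU_J\le M$.

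Similarly, fix $z$ and $w_J$. The sum of $\prod_{i\notin J}q_i$ over the other letters is at most 1. So by (7),
$$\sum xV_J\le\sum_z\sum_{|\alpha|=|J|}c(z,\alpha)\le M.$$

There are at most $d^3$ choices of $(k,J)$. Put $K=100d^3$. By Markov's inequality, the pairs for which some $U_J$ or $V_J$ exceeds $K$ have weight at most $M/50$.

Since $\frac1{10}+\frac1{50}<\frac18$, there is a pair $(y,w)$ of positive weight such that every rotation of $w$ splits and all $U_J$ and $V_J$ are at most $K$. Let $k=|w|$.

For each position $s$, the rotation that starts at $s$ splits. By permutation invariance, this gives an interval $J(s)$ starting at $s$ with
$$x(y,w)\le4d^{-8}c(z,w_{J(s)})\,r_{J(s)}.$$
The bounds on $U_{J(s)}$ and $V_{J(s)}$ then give
$$\prod_{i\in J(s)}p_i\le 4K^2d^{-8}\,b(z)\prod_{i\in J(s)}q_i.\tag{8}$$

The map $s\mapsto s+|J(s)|\pmod k$ has a cycle, say of length $L$. The intervals along this cycle follow one another around the circle and return to their starting point. So they cover every position exactly $m$ times, for some $1\le m\le L$.

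Multiplying (8) along the cycle and using (7), we obtain
$$\left(\frac{x(y,w)}{a(y)}\right)^m\le\left(4K^2d^{-8}b(z)\right)^L\left(\frac{x(y,w)}{b(z)}\right)^m.$$
As $a(y)\le1$ and $b(z)\le d$, this implies
$$1\le(4K^2d^{-7})^L=(40000/d)^L,$$
which is false for large $d$. ∎

### A.4 Routing time

**Proof of Lemma 6.1.** We first bound the effect of one update on an arbitrary law $\nu$. For a $v$-class $C$, let $\nu_C$ be the conditional law on $C$. Let $\pi_C$ be the law on $C$ proportional to $e^{-d^3\Psi}$, and let $u_C$ be uniform on the minimisers. Since $|C|\le2(d!)^{d+1}$,
$$\mathrm{KL}(u_C\|\pi_C)\le|C|e^{-d^3}\le\eta:=e^{-d^3/2}.$$
The operator $T_v$ preserves the mass of each class, so the chain rule gives
$$F(\nu)-F(T_v\nu)=\sum_C\nu(C)\big[\mathrm{KL}(\nu_C\|\pi_C)-\mathrm{KL}(u_C\|\pi_C)\big].$$
The triangle inequality for the Hellinger distance gives $h^2(\nu_C,u_C)\le2\,\mathrm{KL}(\nu_C\|\pi_C)+2\eta$. Hence
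$$F(\nu)-F(T_v\nu)\ge\tfrac12D_v(\nu)-2\eta.\tag{9}$$

Let $V$ be the parity class being updated. Let $\Lambda\subseteq V$ contain each node independently with probability $\delta$. Let $\mu^\Lambda$ be the law after the nodes of $\Lambda$ are updated, and put $\varphi(\delta)=\mathbb E_\Lambda F(\mu^\Lambda)$.

For $v\in\Lambda$ we have $D_v(\mu^\Lambda)=0$, so $D_v(\mu^\Lambda)\le D_v(\mu^{\Lambda\setminus\{v\}})$ for every $v\in V$. Thus (9) gives
$$-\varphi'(\delta)=\sum_{v\in V}\mathbb E_\Lambda\big[F(\mu^{\Lambda\setminus\{v\}})-F(\mu^{\Lambda\cup\{v\}})\big]\ge\frac12\,\mathbb E_\Lambda\sum_{v\in V}D_v(\mu^\Lambda)-2^d\eta.\tag{10}$$

Now consider a node $u\notin V$. If $u$ has no neighbour in $\Lambda$, then $D_u(\mu^\Lambda)=0$, by commutation and the invariance of $\mu$. Otherwise, $D_u(\mu^\Lambda)$ is at most twice the probability that some edge at $u$ is occupied.

The edge of each packet has one endpoint $v\in V$, and the updates do not change this endpoint. The other endpoint can have a neighbour in $\Lambda$ only if $\Lambda$ contains one of the at most $d^2$ nodes within distance 2 of $v$. Consequently,
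$$\mathbb E_\Lambda\sum_{u\notin V}D_u(\mu^\Lambda)\le2d^2\delta M.$$

Every $\mu^\Lambda$ is symmetric, and its expected number of packets is at least that of $\mu'$. So Theorem 5.1 gives $D(\mu^\Lambda)\ge d^{-43}M$.

For $\delta\le d^{-45}/4$, the right-hand side of (10) is therefore at least $d^{-43}M/4-2^d\eta$. For all other $\delta$, it is at least $-2^d\eta$. Integrating over $[0,1]$ gives
$$F(\mu)-F(\mu')\ge d^{-88}M/16-2^d\eta\ge d^{-88}M/32.\qquad∎$$

**Proof of Theorem 6.2.** We use the following consequence of [3]. There is a constant $c>0$ such that, for every large even $k$, some 3-regular graph $(V,E)$ on $k$ vertices has at least $ck$ edges leaving each set of $k/2$ vertices.

Fix an integer $q$ with $q^c\ge4$. Let $k$ be the largest even integer with $k(q^3+3q/2)\le d$, so that $k=\Omega(d)$, and take such a graph.

Define a linear map $\phi:\mathbb F_2^d\to\mathbb F_2^{E\times[q]}$ as follows, writing $\mathbf b_{f,i}$ for the basis vectors of the target.

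- For each $(f,i)\in E\times[q]$, reserve one coordinate and map it to $\mathbf b_{f,i}$.
- For each $v\in V$ and each labelling $a$ of the three edges at $v$ by elements of $[q]$, reserve one coordinate $(v,a)$ and map it to $\sum_{f\ni v}\mathbf b_{f,a_f}$.
- Map all remaining coordinates to zero.

The map $\phi$ is onto, so all its fibres have the same size $R$.

Suppose that $\phi(z)=\sum_{f\in E}\mathbf b_{f,a_f}$ for some $a\in[q]^E$. Let $\pi(z)$ be obtained from $z$ by flipping, for each $v\in V$, the coordinate given by $v$ and the restriction of $a$ to its edges. Each vector $\mathbf b_{f,a_f}$ is added twice, so $\phi(\pi(z))=\phi(z)$. Put $\pi(z)=z$ for all other $z$. Then $\pi$ is an involution that moves exactly $q^{|E|}R$ nodes.

At its midpoint, a shortest path from a moved node $z$ to $\pi(z)$ has flipped the coordinates of some set $U\subset V$ of size $k/2$. The image of the midpoint under $\phi$ is the sum of $\mathbf b_{f,a_f}$ over the edges $f$ that do not leave $U$. There are at most $2^kq^{|E|-ck}$ vectors of this form.

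All midpoints therefore lie in a set of at most $2^kq^{|E|-ck}R$ nodes. Some node is thus the midpoint of at least $q^{ck}/2^k\ge2^k$ paths. That node forwards at most $d$ packets per step, so routing takes at least $2^k/d=N^{\Omega(1)}$ steps. ∎
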